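\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ct}{\mathbin{\#}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\title[Braid orbits and groups of Lie type]{Transitivity of the braid group action on generating tuples of finite groups of Lie type}
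\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This note determines the connected components of Hurwitz spaces for finite simple groups of Lie type, once the number of branch points exceeds a constant that depends only on the rank. The field and the conjugacy classes are arbitrary. We adapt to finite groups the Dehn twist method behind the ergodicity theorems of Goldman--Xia and Maret.
\end{abstract}

\maketitle

\section{Introduction}

A Hurwitz space parametrizes the branched covers of the sphere with a given Galois group and given local monodromies. Its connected components are the orbits of a braid group on a finite set of tuples (see Subsection \ref{sec:hurwitz}). Listing these orbits is a problem that goes back to Clebsch and Hurwitz. The main general answer is the theorem of Conway and Parker, which requires every conjugacy class to be repeated a number of times that is large in terms of the group. It gives no information when the number of branch points is fixed and the group runs through a family such as $\PSL_2(\F_q)$. That is the regime of the strong approximation problem for character varieties (see Subsection \ref{sec:history}), and it is the subject of this paper.

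\subsection{The result}

The \textit{rank} of a finite simple group of Lie type is the rank of the ambient simple algebraic group. Let $Q$ be such a group and let $G$ be its universal central extension. For instance, $G=\SL_m(\F_q)$ when $Q=\PSL_m(\F_q)$ and $q>9$. Given conjugacy classes $\bC=(C_1,\ldots,C_n)$ of $G$ and an element $\gamma\in G$, let
\[
X_\gamma(G,\bC):=\big\{(x_1,\ldots,x_n)\in C_1\times\ldots\times C_n : x_1\cdots x_n=\gamma,\ \langle x_1,\ldots,x_n\rangle=G\big\}.
\]
The pure braid group $P_n$ acts on this set. We prove

\begin{thmx}\label{thm:A}
For every $r\geq 1$ there is an integer $n_0(r)$ with the following property. Let $G$ be the universal central extension of a finite simple group of Lie type of rank at most $r$, and let $n\geq n_0(r)$. Then, for all non-central classes $C_1,\ldots,C_n$ and every $\gamma\in G$, the set $X_\gamma(G,\bC)$ is nonempty and $P_n$ acts transitively on it.
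\end{thmx}

The bound does not depend on the field, and the classes may be pairwise distinct.

The idea comes from the proofs of ergodicity in \cite{GX11} and \cite{Mar22}. There, a Dehn twist rotates each orbit of a twist flow by the angle of the holonomy, so it fills the orbit when this angle is irrational. The angle of a crossing curve varies along the orbit, and enough twists together act locally transitively. In a finite group we replace an irrational angle by a large order, and transversality by the growth of product sets. The proof has three steps.
\begin{enumerate}
\item Twist along one curve whose holonomy has large order. For most powers of the twist, many disjoint crossing curves acquire large order at the same time.
\item Multiply the resulting twist orbits. They grow until simple closed curves realize every element of $Q$. This lets us prescribe all but boundedly many entries of a tuple.
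\item Deduce that the extra branch points needed in the Conway--Parker theorem can be cancelled.
\end{enumerate}

Theorem \ref{thm:A} classifies the orbits for the simple group itself. Let $Z\cong H_2(Q,\Z)$ be the centre of $G$ and let $C_1,\ldots,C_n$ now be non-trivial classes of $Q$. Choose a class $\widehat C_i$ of $G$ above each $C_i$. Let $Z_\bC$ be the subgroup generated by the $z\in Z$ such that $z\widehat C_i=\widehat C_i$ for some $i$. Every tuple in $X_1(Q,\bC)$ lifts to $\widehat C_1\times\ldots\times\widehat C_n$, and the product of the lifts is well defined in $Z/Z_\bC$. It is called the \textit{lifting invariant}.

\begin{thmx}\label{thm:B}
Let $Q$ be a finite simple group of Lie type of rank at most $r$ and let $n\geq n_0(r)$. For all non-trivial classes $C_1,\ldots,C_n$, the lifting invariant is a bijection from the set of $P_n$-orbits in $X_1(Q,\bC)$ to $Z/Z_\bC$. Hence the corresponding Hurwitz space has exactly $|Z/Z_\bC|$ connected components.
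\end{thmx}

For example, if $q>9$ is odd, $n\geq n_0(1)$ and one of the classes consists of involutions, then the Hurwitz space for $\PSL_2(\F_q)$ is connected. We also obtain strong approximation for spheres with many punctures.

\begin{corx}\label{cor:C}
Let $n\geq n_0(m-1)$ and let $x_1,\ldots,x_n$ be non-scalar matrices that generate a Zariski dense subgroup of $\SL_m(\Z)$ and have product $1$. For all but finitely many primes $p$, the $P_n$-orbit of $(x_1,\ldots,x_n)$ surjects onto $X_1(\SL_m(\F_p),\bC)$, where $C_i$ is the class of $x_i$ modulo $p$.
\end{corx}

The constant $n_0(r)$ given by the proof is very large and we do not compute it. Small values of $n$, such as $n=4$, are not covered.

\subsection{A brief note on Hurwitz spaces}\label{sec:hurwitz}

Let $\Sigma_{0,n}$ be the sphere with $n$ labelled punctures. Its fundamental group is generated by peripheral loops $c_1,\ldots,c_n$ with the single relation $c_1\cdots c_n=1$. So $X_1(Q,\bC)$ is the set of surjections $\pi_1(\Sigma_{0,n})\to Q$ that send $c_i$ into $C_i$. Its quotient by conjugation is a finite analogue of a relative character variety, and $P_n$ acts on the quotient through the pure mapping class group of $\Sigma_{0,n}$.

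By Riemann's existence theorem, this quotient is also the set of $Q$-covers of the sphere with $n$ given branch points and local monodromies $C_1,\ldots,C_n$. When the labelled branch points vary, the covers form a finite covering of the configuration space, called the (inner) \textit{Hurwitz space}. Its monodromy is the action of $P_n$, so its components are the $P_n$-orbits in $X_1(Q,\bC)/Q$. See \cite{FV91} for details and for the role of these components in inverse Galois theory.

\subsection{Historical remarks}\label{sec:history}

Clebsch and Hurwitz proved transitivity for transpositions in the symmetric group \cite{Hur91}. Complete answers are known for other particular classes, for instance for $3$-cycles in the alternating group by Fried \cite{Fri10} and for genus zero covers with pure cycles by Liu--Osserman \cite{LO08}.

For an arbitrary finite group, Conway and Parker showed that the lifting invariant classifies the orbits when each class occurs often enough. Their argument appears in the appendix of \cite{FV91}, and a general version is proved by Wood \cite{Woo21}, following Ellenberg, Venkatesh and Westerland. It has been refined by L\"onne \cite{Lon20}, extended to monodromy groups by Roberts--Venkatesh \cite{RV15}, and extended to higher homology in \cite{EVW16,LL25}. Dunfield--Thurston proved the counterpart for closed surfaces of large genus and compared it with Goldman's ergodicity theorem \cite{DT06,Gol97}. In all these results the group is fixed first and the threshold depends on it.

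Results that are uniform in the group have been obtained on small surfaces. Bourgain--Gamburd--Sarnak \cite{BGS16} and Chen \cite{Che24} proved transitivity on the non-zero Markoff triples modulo every large prime, a statement about $\SL_2(\F_p)$ and the once-punctured torus. Kingsbury-Neuschotz \cite{Kin26} carried the method of \cite{BGS16} over to the four-punctured sphere. For automorphisms of free groups, Avni--Garion \cite{AG08} proved transitivity on generating tuples whose length is large in terms of the Lie rank. We know of no earlier statement for the braid group that is uniform in the field and allows arbitrary classes, even for $\PSL_2(\F_q)$.

Several ingredients are borrowed. Raising the order of a holonomy by twisting is the strategy of \cite{BGS16}. The theorem of Larsen--Pink is used to control subgroups, as in \cite{AG08}. Lemma \ref{lem:stable} is due to Conway and Parker, and Lemma \ref{lem:ruzsa} is an instance of the non-commutative Ruzsa calculus of \cite{Tao08}. Section \ref{sec:cancel} is modelled on the connectivity of arc complexes in homological stability, checked on generators as in \cite{Put08}.

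\subsection{Organization of the paper}

Section \ref{sec:prelim} sets up the calculus of tuples and states what we need about groups of Lie type. Section \ref{sec:skeleton} deduces Theorem \ref{thm:A} from two technical lemmata, which are proved in Sections \ref{sec:cancel} and \ref{sec:key}. Theorem \ref{thm:B} and Corollary \ref{cor:C} are derived in Remark \ref{rem:BC}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tuples and braids}

We write $a^g:=g^{-1}ag$. A tuple $x=(x_1,\ldots,x_n)$ of elements of a finite group has length $|x|:=n$ and product $\partial x:=x_1\cdots x_n$, and it generates a subgroup $\langle x\rangle$. Its \textit{type} is the multiset of the conjugacy classes of its entries. We write $x^g$ for the entrywise conjugate and $x\ct y$ for the concatenation. A \textit{block} of $x$ is a tuple of consecutive entries.

The standard generator $\sigma_i$ of the braid group $B_n$ replaces $(x_i,x_{i+1})$ by $(x_{i+1},x_i^{x_{i+1}})$. Two tuples in the same $B_n$-orbit are \textit{equivalent}, written $x\sim y$. They have the same type and product and generate the same subgroup. The entry on a given strand only changes within its conjugacy class. Crossing two blocks gives
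\begin{equation}\label{eq:cross}
x\ct y\ \sim\ y\ct x^{\partial y}\ \sim\ y^{(\partial x)^{-1}}\ct x.
\end{equation}
We use two consequences of \eqref{eq:cross} throughout. Suppose that a tuple is cut into blocks.
\begin{itemize}
\item The blocks can be put in any order, at the cost of replacing each of them by a conjugate.
\item Any \textit{selection} of blocks can be brought to the front, unchanged and in their original order. The other blocks are replaced by conjugates.
\end{itemize}
We say that $x$ \textit{carries} $y_1,\ldots,y_k$ if these tuples occur as disjoint blocks of one tuple equivalent to $x$.

\subsection{Relation to Dehn twists}

A block $y$ corresponds to a simple closed curve in the punctured disc with holonomy $\partial y$. The Dehn twist along this curve is the full twist on the strands of $y$. It conjugates $y$ by $\partial y$ and leaves the other entries alone, exactly as in \cite[Section 2.2]{Mar22}. Thus
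\begin{equation}\label{eq:twist}
y\sim y^{g}\quad\text{for every } g\in\langle\partial y\rangle.
\end{equation}
We measure the size of an orbit by the holonomies of its simple closed curves.

\begin{dfn}
Let $S(x):=\{\partial y : x\sim y\ct y'\}$, where $y$ and $y'$ may be empty.
\end{dfn}

The set $S(x)$ depends only on the equivalence class of $x$, and $S(x^g)=S(x)^g$. It contains $1$ and the entries of $x$, and it is contained in $\langle x\rangle$. If $x\sim x_1\ct x_2$ and $y\sim y_1\ct y_2$, then selecting $x_1$ and $y_1$ shows that
\begin{equation}\label{eq:product}
S(x\ct y)\supset S(x)S(y).
\end{equation}

\subsection{Finite simple groups of Lie type}

We fix $r$ for the rest of the paper.

\begin{thm}\label{thm:growth}
There are $\varepsilon,\delta\in(0,1)$, depending only on $r$, such that every finite simple group $L$ of Lie type of rank at most $r$ has the following properties.
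\begin{enumerate}
\item If $D$ generates $L$, then $D^3=L$ or $|D^3|\geq|D|^{1+\varepsilon}$.
\item If $A_1,A_2,A_3\subset L$ each have at least $|L|^{1-\delta}$ elements, then $A_1A_2A_3=L$.
\item Every proper subgroup of $L$ has index at least $|L|^\delta$.
\end{enumerate}
\end{thm}

The first item is the product theorem of Pyber--Szab\'o and Breuillard--Green--Tao \cite{PS16,BGT11}. By Landazuri--Seitz \cite{LS74}, the non-trivial complex representations of $L$ have degree at least $|L|^{4\delta}$ for a suitable $\delta$. This gives the third item, and it gives the second by Gowers' theorem on quasirandom groups \cite{Gow08,NP11}.

\begin{thm}[{\cite[Theorems 0.5 and 0.6]{LP11}}]\label{thm:LP}
Let $\bG$ be a split adjoint simple group over $\Z$. There is a representation $V_1$ of $\bG$ with the following property. Let $H\subset\bG(\overline\F_p)$ be a finite subgroup such that every $H$-invariant subspace of $V_1\otimes\overline\F_p$ is $\bG$-invariant. Then there is a Frobenius map $F$ such that $[\bG^F,\bG^F]$ is simple and $[\bG^F,\bG^F]\subset H\subset\bG^F$.
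\end{thm}

We need it in the following form, which is derived in Subsection \ref{sec:last}. The \textit{span} of a group acting on $V$ is its linear span in $\End(V)$.

\begin{prop}\label{prop:V}
There are integers $d,\kappa,q_0$, depending only on $r$, with the following property. Let $Q$ be simple of Lie type in characteristic $p$, of rank at most $r$, with $|Q|>q_0$. Then $Q$ has a representation $V$ over $\overline\F_p$ of dimension at most $d$ such that:
\begin{enumerate}
\item $Q$ acts faithfully and irreducibly on a direct summand $V_0$ of $V$.
\item Let $H\subset Q$ be a subgroup with $|H|>q_0$ and with the same span as $Q$. Then $H$ has a normal subgroup $H_1$ of index at most $\kappa$ which is simple of Lie type of rank at most $r$. Moreover, every non-trivial normal subgroup of $H$ has the same span as $Q$.
\end{enumerate}
\end{prop}

The nonemptiness in Theorem \ref{thm:A} follows from standard estimates.

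\begin{lem}\label{lem:nonempty}
In the setting of Theorem \ref{thm:A}, the set $X_\gamma(G,\bC)$ is nonempty if $n$ is large in terms of $r$.
\end{lem}
\begin{proof}
By Gluck's bound \cite{Glu93}, there is $\nu=\nu(r)>0$ such that $|\chi(c)|\leq|G|^{-\nu}\chi(1)$ for every non-trivial irreducible character $\chi$ and every non-central $c$. (Finitely many groups can be absorbed by shrinking $\nu$, since $|\chi(c)|<\chi(1)$ in any quasisimple group.) By Frobenius' formula, a product of more than $1/\nu$ non-central classes is all of $G$.

Let $K$ be a maximal subgroup of $G$, with permutation character $\pi$. The proportion of the class of $c$ that lies in $K$ is $\pi(c)/\pi(1)$. This is less than $1$ and at most $|G|^{-\nu}+[G:K]^{-1}$. By Theorem \ref{thm:growth}(3), it is at most $|G|^{-\nu'}$ for some $\nu'=\nu'(r)>0$. There are $O(|G|^{3/2})$ maximal subgroups \cite{LPS07}. So a bounded number of random elements of $C_1,C_2,\ldots$ generate $G$ with positive probability. We use the remaining entries to adjust the product.
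\end{proof}

\section{The skeleton of the proof}\label{sec:skeleton}

We first recall why two tuples with the same type and product become equivalent after adding entries. We then state the two technical lemmata and use them to remove these entries.

\begin{conv}
In Sections \ref{sec:skeleton} and \ref{sec:cancel}, $G$ is the universal central extension of a simple group $Q$ of Lie type of rank at most $r$. Tuples in $G$ have non-central entries. A tuple is \textit{generating} if it generates $G$, which is the case as soon as its image generates $Q$.
\end{conv}

\subsection{Stable equivalence}

\begin{lem}[Conway--Parker]\label{lem:stable}
Let $x,y$ be generating tuples with the same type and product. Then $u\ct x\sim u\ct y$ for some tuple $u$ all of whose entries are conjugate to entries of $x$.
\end{lem}
\begin{proof}
Let $\mathcal C$ be the union of the classes occurring in $x$. The equivalence classes of tuples in $\mathcal C$ form a monoid under concatenation. For $a\in\mathcal C$, the tuple made of $|G|$ copies of $a$ has product $1$, so it is central by \eqref{eq:cross}. Let $\omega$ be the concatenation of these tuples over all $a\in\mathcal C$. Inverting $\omega$ makes every $(a)$ invertible and yields a group $U$. Two tuples agree in $U$ if and only if they become equivalent after adding some copies of $\omega$.

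The product extends to a surjection $\partial\colon U\to G$. By \eqref{eq:cross}, we have $u^{-1}(a)u=(a^{\partial u})$ for $u\in U$, so its kernel is central. Every central extension of $G$ splits and $G$ is perfect. Hence $U\to G\times U^{\mathrm{ab}}$ is an isomorphism. The image of a tuple in $U^{\mathrm{ab}}$ depends only on its type. So $x$ and $y$ agree in $U$.
\end{proof}

\subsection{Two technical lemmata}

The first lemma carries out steps (1) and (2) of the introduction. Its proof is given in Section \ref{sec:key}.

\begin{lem}[Key Lemma]\label{lem:key}
There is an integer $h=h(r)\geq 2$ such that every tuple of at least $h$ non-trivial elements that generates $Q$ carries three blocks $z$ with $S(z)=Q$.
\end{lem}

It has the following consequence, proved in Subsection \ref{sec:prescribe}.

\begin{cor}\label{cor:prescribe}
Let $x$ be a generating tuple in $G$ with $|x|\geq h$.
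\begin{enumerate}
\item Choose a strand and a conjugate $c$ of its entry. Some braid moves this strand to the first position and turns $x$ into $(c)\ct y$ with $y$ generating.
\item If the type of $u$ is contained in that of $x$ and $|x|-|u|\geq h-1$, then $x\sim u\ct y$ with $y$ generating.
\end{enumerate}
\end{cor}

The second lemma trades superfluous entries for an arbitrary generating tuple of fixed length. It is deduced from Corollary \ref{cor:prescribe} in Section \ref{sec:cancel}.

\begin{lem}[Cancellation Trick]\label{lem:cancel}
Let $E$ be a generating tuple of length $2h$. Let $u,x,y$ be tuples with $|x|\geq 2h$ and $u\ct x\sim u\ct y$. Then $E\ct x\sim E\ct y$ in each of the following cases.
\begin{enumerate}
\item The tuple $u$ has a single entry, which is conjugate to an entry of $x$.
\item Every entry of $u$ is conjugate to at least $h+1$ entries of $x$.
\end{enumerate}
\end{lem}

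\subsection{Prescribing entries}\label{sec:prescribe}

\begin{proof}[Proof of Corollary \ref{cor:prescribe}]
Apply the Key Lemma to the image of $x$ in $Q$. The chosen strand avoids two of the three blocks. After reordering, we get $x\sim(a)\ct z\ct z'\ct\cdots$, where $a$ is the entry on the chosen strand and the images of $S(z)$ and $S(z')$ are all of $Q$. In particular $z'$ is generating.

Write $c=a^g$. We have $z\sim z_1\ct z_2$ with $\partial z_1$ equal to $g$ modulo the centre. By \eqref{eq:cross},
\[
(a)\ct z_1\sim z_1\ct(c)\sim(c)\ct z_1^c.
\]
The block $z'$ is untouched, which proves (1). Item (2) follows by iteration.
\end{proof}

\subsection{The conclusion}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $n\geq 4h(h^2+1)$ be large enough for Lemma \ref{lem:nonempty}, and let $x,y\in X_\gamma(G,\bC)$. We first show that $x\sim y$.

Put $k:=2h^2$. Inside the type of $x$, choose disjoint sub-multisets $\tau,\tau_0,\ldots,\tau_k$ of size $2h$. By Corollary \ref{cor:prescribe}(2), each $\tau_i$ is the type of some generating tuple $E_i$. Let $R$ be any tuple of the remaining type. The same corollary gives
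\begin{equation}\label{eq:normal}
x\sim R\ct E_k\ct\cdots\ct E_0\ct x',\qquad y\sim R\ct E_k\ct\cdots\ct E_0\ct y',
\end{equation}
where $x'$ and $y'$ are generating of type $\tau$. They have the same product. By Lemma \ref{lem:stable}, $u\ct x'\sim u\ct y'$ for some $u$ with entries in the classes of $\tau$.

After enlarging and reordering $u$, we may write $u=u_1\ct u_2$, where $u_2$ has exactly $h$ entries in each class of $\tau$. So $|u_2|\leq k$. Case (2) of the Cancellation Trick removes $u_1$ and gives
\[
E_0\ct u_2\ct x'\sim E_0\ct u_2\ct y'.
\]
By \eqref{eq:cross}, $E_0\ct u_2\sim(c)\ct u_3\ct E_0$, where $(c)\ct u_3$ is a conjugate of $u_2$. Since $c$ is conjugate to an entry of $x'$, case (1) gives
\[
E_1\ct u_3\ct E_0\ct x'\sim E_1\ct u_3\ct E_0\ct y'.
\]
We repeat this for each entry of $u_2$ and obtain $E_j\ct\cdots\ct E_0\ct x'\sim E_j\ct\cdots\ct E_0\ct y'$ with $j=|u_2|\leq k$. Now \eqref{eq:normal} shows that $x\sim y$.

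A braid that takes $x$ to $y$ only permutes positions with equal classes. To make it pure, it suffices to find, whenever $C_i=C_j$, a braid that fixes $y$ and induces the transposition $(i\,j)$. Apply Corollary \ref{cor:prescribe}(1) twice to bring the strands $i$ and $j$ to the first two positions with equal entries. The resulting tuple is fixed by $\sigma_1$, so a conjugate of $\sigma_1$ is the required braid.
\end{proof}

\begin{rem}\label{rem:BC}
Pure braids preserve the lifting invariant. Suppose that $x,y\in X_1(Q,\bC)$ have the same invariant. The products of their lifts differ by an element $z_1\cdots z_n$ with $z_i\in Z$ and $z_i\widehat C_i=\widehat C_i$. Multiplying the $i$th lift of one tuple by $z_i$ makes the products equal, and Theorem \ref{thm:A} applies. Every value of the invariant occurs, by Theorem \ref{thm:A} with $\gamma\in Z$. The invariant is also unchanged by conjugation, so passing to $X_1(Q,\bC)/Q$ does not merge orbits. This proves Theorem \ref{thm:B}.

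In Corollary \ref{cor:C}, for all but finitely many $p$ the matrices $x_i$ remain non-scalar modulo $p$ and generate $\SL_m(\F_p)$ \cite{MVW84}. So it follows from Theorem \ref{thm:A} as well.
\end{rem}

\section{Proof of the Cancellation Trick}\label{sec:cancel}

We want to remove an entry by working inside a short block, in a way that does not depend on the block. A short block need not be generating, and $E$ serves to make up for this.

By Corollary \ref{cor:prescribe}(2), there is a generating tuple $e$ of length $h$ whose type is contained in that of $E$. By the same corollary and \eqref{eq:cross}, for every $g\in G$ we have $E\sim E_g\ct e^g$ for some $E_g$.

A \textit{substitution} replaces a block $t$ of length $h$ by a tuple $t_1$ such that $e^g\ct t\sim e^g\ct t_1$ for some $g\in G$. Let $\equiv$ be the equivalence relation generated by $\sim$ and substitutions. It preserves types and products, and it is compatible with concatenation and conjugation.

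\begin{lem}\label{lem:equiv}
If $x\equiv y$, then $E\ct x\sim E\ct y$. If $|w|\geq h$ and $w$ has an entry conjugate to $c$, then $w\equiv(c)\ct w'$ for some $w'$.
\end{lem}
\begin{proof}
For the first claim it is enough to treat one substitution. Replace $E$ by $E_g\ct e^g$ and move $e^g$, unchanged, until it stands just before $t$. Replace $e^g\ct t$ by $e^g\ct t_1$ and undo the previous moves.

For the second claim, bring the given entry into the block $t$ of the first $h$ entries. The tuple $e\ct t$ is generating, so $e\ct t\sim e\ct(c)\ct t'$ by Corollary \ref{cor:prescribe}(2). Hence $t\equiv(c)\ct t'$.
\end{proof}

Fix a non-central element $c$, and call an entry or a strand \textit{special} if it is conjugate to $c$. A pair of tuples $(w,v)$ is \textit{admissible} if each has length at least $h$ and contains a special entry. In that case, we write $w\equiv(c)\ct w'$ and let $\cD(w,v)$ be the $\equiv$-class of $w'\ct v$.

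\begin{lem}\label{lem:D}
The class $\cD(w,v)$ does not depend on $w'$. For admissible pairs:
\begin{enumerate}
\item $\cD(w,v)$ depends only on the $\equiv$-classes of $w$ and $v$,
\item $\cD(w,v)=\cD(v,w^{\partial v})$,
\item $\cD(w,u\ct v)=\cD(w\ct u,v)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write also $v\equiv(c)\ct v'$. Then $\partial v=c\,\partial v'$, so $c^{\partial v}=c^{\partial v'}$. Using \eqref{eq:cross},
\[
w'\ct v\equiv w'\ct(c)\ct v'\sim(c)\ct v'\ct w'^{\,\partial v}\sim v'\ct(c^{\partial v})\ct w'^{\,\partial v}\equiv v'\ct w^{\partial v}.
\]
The last tuple does not involve $w'$, and it represents $\cD(v,w^{\partial v})$. This proves independence and (2). Items (1) and (3) then follow from the definition.
\end{proof}

\begin{lem}\label{lem:braid}
Let $X$ be a tuple of length $n\geq 2h+1$ with at least two special entries. Then $\cD(w,v)$ takes the same value $\cD(X)$ on all admissible pairs with $w\ct v\sim X$.
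\end{lem}
\begin{proof}
Consider first the tuples $Y$ of length $n$ whose first and last entries are special. Cutting $Y$ after position $k$, with $h\leq k\leq n-h$, gives an admissible pair. By Lemma \ref{lem:D}(3), its value $f(Y)$ under $\cD$ does not depend on $k$. We claim that $f$ is invariant under the group $\Gamma$ of braids whose permutation fixes $1$ and $n$.

The group $\Gamma$ is generated by $\sigma_1^2,\sigma_2,\ldots,\sigma_{n-2},\sigma_{n-1}^2$ and the full twist $\Delta^2$. Indeed, the elements listed before $\Delta^2$ realize all permutations of $\{2,\ldots,n-1\}$, as well as all the standard generators $A_{ij}$ of $P_n$ except $A_{1n}$. Moreover, $\Delta^2$ is a product of all the $A_{ij}$, each occurring once.

For a power of $\sigma_i$, cut at some $k\neq i$ and use Lemma \ref{lem:D}(1). The full twist conjugates $Y=w\ct v$ by $\partial Y=\partial w\,\partial v$. By \eqref{eq:twist} and Lemma \ref{lem:D}(1),(2),
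\[
\cD(w,v)=\cD(w^{\partial w},v^{\partial v})=\cD(v^{\partial v},w^{\partial Y})=\cD(w^{\partial Y},v^{\partial Y}).
\]
This proves the claim.

Now let $s,s'$ be distinct special strands of $X$. Consider the braids that take $X$ to $w\ct v$, with $(w,v)$ admissible, $s$ ending in $w$ and $s'$ ending in $v$. Braiding inside $w$ and $v$ does not change $\cD(w,v)$, so we may assume that $s$ ends first and $s'$ ends last. Two such braids differ by an element of $\Gamma$. So they all give the same value $\cD_{s,s'}$. Lemma \ref{lem:D}(2) shows that $\cD_{s,s'}=\cD_{s',s}$. If $s''$ is a third special strand, then placing $s'$ and $s''$ in $v$ shows that $\cD_{s,s'}=\cD_{s,s''}$. Hence all these values agree.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cancel}]
Suppose that $|x|\geq 2h$ and that $x$ has a special entry. Write $x\sim x_1\ct x_2$, where $x_2$ has length $h$ and contains this entry. The admissible pair $((c)\ct x_1,x_2)$ shows that $\cD((c)\ct x)$ is the $\equiv$-class of $x$. So $(c)\ct x\sim(c)\ct y$ implies $x\equiv y$. With Lemma \ref{lem:equiv}, this proves case (1).

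Next, let $X$ have length at least $2h+1$ and at least $h+2$ special entries. We check that a substitution of $t_1$ for $t$ does not change $\cD(X)$. Bring this block to the front. Since $\partial t=\partial t_1$, the two tuples become $t\ct Y$ and $t_1\ct Y$ with the same $Y$. The tuple $Y$ has length at least $h+1$ and at least two special entries. So $Y\sim Y_1\ct Y_2$, where $|Y_2|=h$ and both parts have a special entry. By Lemma \ref{lem:D}(1), $\cD(t\ct Y_1,Y_2)=\cD(t_1\ct Y_1,Y_2)$.

It follows that $(c)\ct x\equiv(c)\ct y$ implies $x\equiv y$, whenever $|x|\geq 2h$ and $x$ has at least $h+1$ special entries. In case (2), we use this to remove the entries of $u$ one at a time. We get $x\equiv y$ and conclude by Lemma \ref{lem:equiv}.
\end{proof}

\section{Proof of the Key Lemma}\label{sec:key}

In this section tuples consist of non-trivial elements of $Q$. With the constants of Theorem \ref{thm:growth} and Proposition \ref{prop:V}, put
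\[
N:=d^2,\qquad \lambda:=d^2(d+1),\qquad \eta:=\frac{\min(\varepsilon,\delta)}{24\kappa+4}.
\]
Fix an integer $m_0>q_0$ such that every $m\geq m_0$ satisfies
\begin{equation}\label{eq:m0}
(m/\kappa)^{1+\varepsilon}>m^{1+\varepsilon/2},\quad m/\kappa\geq m^{(1+\delta/2)(1-\delta)},\quad (m/\kappa)^{1+\delta}\geq m^{1+\eta}.
\end{equation}
All these constants depend only on $r$. So do all the bounds below, apart from the parameters that we indicate.

\subsection{Producing many blocks}

Even in a generating tuple, most entries may lie in one small subgroup. We remedy this by dragging blocks around a single puncture.

\begin{lem}\label{lem:drag}
Let $K$ be a subgroup of $Q$ that is not normalized by $\langle x\rangle$. Suppose that $x$ carries $z_1,\ldots,z_{2k}$, all of whose entries normalize $K$. Then $x$ carries the $k$ blocks $z_{2i-1}\ct z_{2i}^{c_i}$, for some elements $c_i$ that do not normalize $K$.
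\end{lem}
\begin{proof}
Bring the $z_i$ to the front. One of the remaining entries, say $c$, does not normalize $K$. Place it just after $z_{2k}$. By \eqref{eq:cross},
\[
z_{2k-1}\ct z_{2k}\ct(c)\sim z_{2k-1}\ct(c)\ct z_{2k}^c\sim(c')\ct z_{2k-1}\ct z_{2k}^c,
\]
where $c'$ is the conjugate of $c$ by $(\partial z_{2k-1})^{-1}$. So $c'$ does not normalize $K$ either, and we continue with the preceding pair.
\end{proof}

\begin{lem}\label{lem:spread}
Let $\cF$ be a family of subgroups of $Q$ that contains $Q$, is closed under intersection and conjugation, and has no chain of length more than $\ell$. Suppose that no proper member of $\cF$ contains a non-trivial normal subgroup of $\langle x\rangle$. If $|x|$ is large in terms of $k$ and $\ell$, then $x$ carries $k$ blocks none of which is contained in a proper member of $\cF$.
\end{lem}
\begin{proof}
The \textit{closure} of a block is the smallest member of $\cF$ that contains it. Its \textit{height} is the length of the longest chain in $\cF$ that ends at its closure. Single entries have height at least $0$. So it suffices to prove the following for $j$ smaller than the height of $Q$: if $x$ carries $2k^2$ nonempty blocks of height at least $j$, then it carries $k$ blocks of height at least $j+1$.

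Make the blocks consecutive and group them into $k$ runs of $2k$ blocks. We are done unless some run has height exactly $j$. Then all the blocks of this run have the same closure $K\neq Q$. The group $K\cap\langle x\rangle$ is non-trivial, so it is not normal in $\langle x\rangle$. Thus Lemma \ref{lem:drag} applies. It produces $k$ blocks whose closures contain both $K$ and a conjugate of $K$ different from $K$.
\end{proof}

\begin{lem}\label{lem:plusone}
If each of $z_1,\ldots,z_m$ generates a group of order at least $m$, then $|S(z_1\ct\cdots\ct z_m)|\geq m$.
\end{lem}
\begin{proof}
The sets $S(z_1\ct\cdots\ct z_j)$ increase with $j$. If they increase strictly, we are done. Otherwise, by \eqref{eq:product}, one of them is stable under right multiplication by some $S(z_j)$. It contains $1$, so it contains $\langle z_j\rangle$.
\end{proof}

If $|Q|\leq m_0$, the Key Lemma follows from Lemma \ref{lem:spread}, applied to the family of all subgroups, and from Lemma \ref{lem:plusone}. From now on we assume that $|Q|>m_0$. We view $Q$ inside $\End(V)$ and denote its span by $\cA$.

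\begin{dfn}
A tuple $z$ is \textit{full} if $\langle z\rangle$ spans $\cA$. It is \textit{$m$-rich} if it is full and $|S(z)|\geq m$. It is \textit{ample} if $\cA$ is spanned by the set
\[
S^+(z):=\{\partial y : z\sim y\ct y' \text{ with $y$ full}\}.
\]
\end{dfn}

These properties are preserved by equivalence and conjugation. Ample tuples are full.

\begin{cor}\label{cor:many}
Let $|x|$ be large in terms of $k$.
\begin{enumerate}
\item If $x$ generates $Q$, then $x$ carries $k$ blocks that are $m_0$-rich.
\item If $x$ is full and $|\langle x\rangle|\geq m_0$, then $x$ carries $k$ ample blocks.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\cF_0$ consist of the intersections of $Q$ with the unital subalgebras of $\End(V)$. Its members are determined by their spans, so its chains have length at most $N$. A tuple is full if and only if it lies in no proper member of $\cF_0$.

For (1), add to $\cF_0$ all subgroups of order at most $m_0$. Chains now have length at most $N+m_0$. As $Q$ is simple, Lemma \ref{lem:spread} gives many full blocks that generate groups of order more than $m_0$. We concatenate them $m_0$ at a time and use Lemma \ref{lem:plusone}.

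For (2), Proposition \ref{prop:V}(2) shows that Lemma \ref{lem:spread} applies to $\cF_0$. It remains to see that $z_0\ct\cdots\ct z_N$ is ample when all the $z_i$ are full. Let $\cA_j$ be the span of $S(z_1\ct\cdots\ct z_j)$. If $\cA_{j-1}=\cA_j$, then by \eqref{eq:product} this space is stable under right multiplication by $\langle z_j\rangle$. It contains $1$, so it equals $\cA$. Hence $\cA_N=\cA$. Finally, $S^+(z_0\ct\cdots\ct z_N)$ contains $\partial z_0\cdot S(z_1\ct\cdots\ct z_N)$.
\end{proof}

\subsection{Twisting along a curve of large order}

The next two lemmata are the finite counterparts of the two facts used in \cite{Mar22}. A twist of large order has long orbits, and along such an orbit some crossing curve usually has large order.

\begin{lem}\label{lem:orbit}
Let $y$ be full and let $\gamma\in Q$ have order $t$. Then some entry of $y$ has at least $t^{1/N}$ conjugates under $\langle\gamma\rangle$. In particular, if $\partial y$ has order $t$, then $|S(y)|\geq t^{1/N}$.
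\end{lem}
\begin{proof}
Choose at most $N$ entries of $y$ that generate the algebra $\cA$. An element of $Q$ that commutes with all of them is central, hence trivial. So the tuple of these entries has $t$ conjugates under $\langle\gamma\rangle$, which gives the first claim. The second follows because $S(y)$ is invariant under conjugation by $\partial y$, by \eqref{eq:twist}.
\end{proof}

\begin{lem}\label{lem:order}
Let $z$ be ample and $s\geq 1$. For all but at most $s^\lambda$ elements $a\in Q$, there is $b\in S^+(z)$ such that $ab$ has order greater than $s$.
\end{lem}
\begin{proof}
By Burnside's theorem, $\cA$ maps onto $\End(V_0)$. So at most $d^2$ elements $b_j\in S^+(z)$ give a basis of $\End(V_0)$. The map $a\mapsto(\tr_{V_0}(ab_j))_j$ is injective on $Q$. The eigenvalues of an element of order $o$ are $o$th roots of unity. So the elements of order at most $s$ have at most $\sum_{o\leq s}o^d\leq s^{d+1}$ different traces. Hence at most $s^{(d+1)d^2}$ elements $a$ are such that every $ab_j$ has order at most $s$.
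\end{proof}

We now turn one block with a large set $S$ into many such blocks. It is essential that the loss in the exponent does not depend on their number. Put $\theta:=1/(4\lambda^2N^2)$.

\begin{prop}\label{prop:copy}
Let $x=Y\ct v$, where $v$ is full, $|\langle v\rangle|\geq m_0$ and $|v|$ is large in terms of $k$. If $M:=|S(Y)|>k^{4\lambda N}$, then $x$ carries $k$ blocks that are $M^\theta$-rich.
\end{prop}
\begin{proof}
By Corollary \ref{cor:many}(2), after reordering and replacing $Y$ by a conjugate,
\[
x\sim u_k\ct\cdots\ct u_1\ct Y\ct z\ct v_1\ct\cdots\ct v_k\ct\cdots,
\]
where $z$ and all the $u_i,v_i$ are ample. Let $u:=u_k\ct\cdots\ct u_1$.

Apply Lemma \ref{lem:order} to $z$ with the threshold $M^{1/(2\lambda)}$. There are at most $M^{1/2}$ exceptions, whereas $\partial u\cdot S(Y)$ has $M$ elements. So we can write $Y\sim Y_1\ct Y_2$ and $z\sim z_1\ct z_2$ in such a way that $\gamma:=\partial(u\ct Y_1\ct z_1)$ has order greater than $M^{1/(2\lambda)}$. Select $u,Y_1,z_1$ and the $v_i$, and twist along the block $u\ct Y_1\ct z_1$ using \eqref{eq:twist}. After a second selection, we obtain
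\begin{equation}\label{eq:family}
x\sim u_k^g\ct\cdots\ct u_1^g\ct v_1\ct\cdots\ct v_k\ct\cdots\quad\text{for every } g\in\langle\gamma\rangle.
\end{equation}

By Lemma \ref{lem:orbit}, each $u_i$ has an entry $a_i$ with at least $M^{1/(2\lambda N)}$ conjugates under $\langle\gamma\rangle$. Apply Lemma \ref{lem:order} to $v_i$ with $s:=M^{1/(4\lambda^2N)}$. There are at most $M^{1/(4\lambda N)}$ exceptions. So the proportion of $g\in\langle\gamma\rangle$ for which $a_i^g$ is an exception is at most $M^{-1/(4\lambda N)}<1/k$. We can thus fix one $g$ such that, for every $i$, some $b_i\in S^+(v_i)$ makes $a_i^gb_i$ of order greater than $s$.

The tuple $u_i^g\ct v_i$ then carries a full block with product $a_i^gb_i$. By Lemma \ref{lem:orbit} and \eqref{eq:product}, it is $s^{1/N}$-rich, and $s^{1/N}=M^\theta$. In \eqref{eq:family}, $u_1^g\ct v_1$ is a block. Move it to the end by selecting all the other blocks. This only conjugates it, and $u_2^g\ct v_2$ becomes a block. Continuing in this way gives the $k$ blocks.
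\end{proof}

\subsection{Growth}

We need an inequality for product sets, whose proof is deferred to Subsection \ref{sec:last}.

\begin{lem}\label{lem:ruzsa}
Let $A,B,W$ be subsets of a finite group with $|A|=|B|=m$, $1\in W$ and $|AWB|\leq\Lambda m$. Then $D:=W\cup W^{-1}$ satisfies $|D^\ell|\leq\Lambda^{2\ell+2}m$ for every $\ell\geq 1$.
\end{lem}

\begin{prop}\label{prop:grow}
Let $x$ generate $Q$ and let $m\geq m_0$. If $x$ carries $k(6\kappa k+2)$ blocks that are $m$-rich, then it carries $k$ blocks that are $\min(m^{1+\eta},|Q|)$-rich.
\end{prop}
\begin{proof}
We may assume that $m$ is an integer. Make the blocks consecutive and group them into $k$ runs. We are done unless some run $Y_0,\ldots,Y_{6\kappa k+1}$ satisfies
\[
|S(Y_0\ct\cdots\ct Y_{6\kappa k+1})|<m^{1+\eta}.
\]
Choose subsets $A\subset S(Y_0)$ and $B\subset S(Y_{6\kappa k+1})$ of size $m$. Put $W:=S(Y_1\ct\cdots\ct Y_{6\kappa k})$ and $D:=W\cup W^{-1}$. By \eqref{eq:product} and Lemma \ref{lem:ruzsa},
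\begin{equation}\label{eq:small}
|D^{6\kappa}|\leq m^{1+(12\kappa+2)\eta}=m^{1+\min(\varepsilon,\delta)/2}.
\end{equation}

The group $H:=\langle D\rangle$ is generated by the entries of $Y_1,\ldots,Y_{6\kappa k}$. It spans $\cA$ and has order at least $m$. Let $H_1$ be the simple normal subgroup given by Proposition \ref{prop:V}. By Schreier's lemma, $D_1:=D^{2\kappa}\cap H_1$ generates $H_1$. Some coset of $H_1$ contains at least $m/\kappa$ elements of $D$, so $|D_1|\geq m/\kappa$. By \eqref{eq:small} and \eqref{eq:m0}, we have $|D_1^3|<|D_1|^{1+\varepsilon}$. Theorem \ref{thm:growth}(1) now gives $D_1^3=H_1$. Therefore
\[
m/\kappa\leq|H_1|\leq m^{1+\delta/2}.
\]

For $1\leq i\leq 6\kappa k$, the set $S(Y_i)\subset H$ has at least $m/\kappa\geq|H_1|^{1-\delta}$ elements in one coset of $H_1$. Since $H_1$ is normal, Theorem \ref{thm:growth}(2) shows that the product of three consecutive sets $S(Y_i)$ contains a whole coset of $H_1$. Among any $\kappa$ elements of $H/H_1$, some consecutive ones have trivial product. So the concatenation $z$ of $3\kappa$ consecutive blocks satisfies $S(z)\supset H_1$. We obtain in this way $2k$ full blocks $z_1,\ldots,z_{2k}$ with entries in $H$ and $S(z_i)\supset H_1$.

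If $H_1=Q$, we are done. Otherwise $H_1$ is not normalized by $\langle x\rangle=Q$, and we apply Lemma \ref{lem:drag} with $K=H_1$. The blocks $z_{2i-1}\ct z_{2i}^{c_i}$ are full, and their sets $S$ contain $H_1H_1^{c_i}$. By Theorem \ref{thm:growth}(3) and \eqref{eq:m0},
\[
|H_1H_1^{c_i}|=|H_1|\cdot[H_1:H_1\cap H_1^{c_i}]\geq|H_1|^{1+\delta}\geq m^{1+\eta}.\qedhere
\]
\end{proof}

We can now finish with an extremal argument.

\begin{proof}[Proof of Lemma \ref{lem:key}]
Fix $j$ with $\theta(1+\eta)^j>1$. Let $k$ be a number of blocks that allows $j$ successive applications of Proposition \ref{prop:grow} and leaves three blocks. Put $M_0:=\max(k^{4\lambda N}+1,\,m_0^{1/\theta})$, and fix $j'$ with $m_0^{(1+\eta)^{j'}}\geq M_0$. These numbers depend only on $r$.

Let $x$ generate $Q$, with $|x|$ large in terms of $r$. Let $M$ be the maximum of $|S(Y)|$ over all decompositions
\begin{equation}\label{eq:max}
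x\sim Y\ct v,\qquad v\text{ full},\quad |\langle v\rangle|\geq m_0,\quad |v|\geq|x|/2.
\end{equation}
There is at least one, with $Y$ empty. We claim that $x$ carries three $\min(M',|Q|)$-rich blocks for some $M'>M$ with $M'\geq m_0$.

If $M\geq M_0$, Proposition \ref{prop:copy} provides $k$ blocks that are $M^\theta$-rich, and $M^\theta\geq m_0$. Applying Proposition \ref{prop:grow} $j$ times gives the claim with $M'=M^{\theta(1+\eta)^j}$. If $M<M_0$, we start instead from Corollary \ref{cor:many}(1) and apply Proposition \ref{prop:grow} $j'$ times. This gives the claim with $M'=M_0$.

Bring the shortest of the three blocks to the front and call it $Y$. The rest of the tuple has length at least $|x|/2$ and contains an $m_0$-rich block. So we have a decomposition as in \eqref{eq:max}, and $|S(Y)|\leq M<M'$. This forces $\min(M',|Q|)=|Q|$. Hence all three blocks satisfy $S(z)=Q$.
\end{proof}

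\subsection{Two last verifications}\label{sec:last}

Only Lemma \ref{lem:ruzsa} and Proposition \ref{prop:V} are left.

\begin{proof}[Proof of Lemma \ref{lem:ruzsa}]
Let $X:=WB$, which contains $B$. Ruzsa's triangle inequality gives $|A||X^{-1}X|\leq|AX|^2$, so $|X^{-1}X|\leq\Lambda^2m$. Since $w=(wb)b^{-1}$ for every $b\in B$, each element of $D$ can be written as $uv^{-1}$ with $u,v\in X$ in at least $m$ ways.

Fix $x_0\in X$ and, for each $g\in D^\ell$, one factorization $g=w_1\cdots w_\ell$ with $w_i\in D$. Every choice of expressions $w_i=u_iv_i^{-1}$ gives
\[
x_0^{-1}gx_0=(x_0^{-1}u_1)(v_1^{-1}u_2)\cdots(v_\ell^{-1}x_0).
\]
The $\ell+1$ factors lie in $X^{-1}X$. They determine $g$, and then $u_1,v_1,u_2,\ldots$ in turn. Hence $|D^\ell|\,m^\ell\leq(\Lambda^2m)^{\ell+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:V}]
We use standard facts on Frobenius maps, for which see \cite{Car85}. Realize $Q$ as the derived group of the fixed points of a Frobenius map on an adjoint simple group $\bG$ over $\overline\F_p$. Let $V_0$ be a non-trivial composition factor of the adjoint representation. Put $V:=V_1\oplus V_0$, with $V_1$ as in Theorem \ref{thm:LP}. The dimension and the weights of $V$ are bounded in terms of $r$.

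Let $F$ be any Frobenius map of $\bG$ and let $L:=[\bG^F,\bG^F]$. The index of $L$ in $\bG^F$ is at most some $\kappa=\kappa(r)$, and it is prime to $p$ when $L$ is large. We claim that $L$ has the same span as $\bG$ when $|L|$ is large in terms of $r$.

Take an $F$-stable maximal torus $T$ in an $F$-stable Borel subgroup with unipotent radical $U$. On the character lattice of $T$, the map $F$ is $q_F$ times an isometry, where $q_F\to\infty$ as $|L|\to\infty$. The characters that are trivial on $T^F$ are those in the image of $F-1$, so the non-zero ones have length at least a constant times $q_F-1$. As $T\cap L$ has index at most $\kappa$ in $T^F$, distinct weights of $V$ have distinct restrictions to $T\cap L$ when $L$ is large. The span of $L$ then contains the projections onto the weight spaces, and so it contains the image of $T$.

The elements of $\bG$ whose image lies in the span of $L$ form a closed subgroup $J$ that contains $T$ and $U^F$. The group $J\cap U$ is closed and normalized by $T$, so it is a product of root subgroups \cite[Proposition 28.1]{Hum75}. For each simple root, some element of $U^F$ has a non-zero coordinate at this root. So $J$ contains all simple root subgroups. The same holds for their opposites. Thus $J=\bG$, which proves the claim.

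For $L=Q$, the claim shows that $Q$ is irreducible on $V_0$. It is then faithful, being simple. This proves (1). If $H$ has the same span as $Q$, then Theorem \ref{thm:LP} gives $H_1:=[\bG^F,\bG^F]\subset H\subset\bG^F$ for some $F$, with $H_1$ simple. When $|H|$ is large, the claim shows that $H_1$ has the same span as $Q$. In particular, its centralizer in $Q$ is trivial. So every non-trivial normal subgroup of $H$ meets $H_1$ non-trivially and therefore contains it. This proves (2).
\end{proof}

\end{document}
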